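\documentclass[12pt]{amsart}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Prob}{\operatorname{Prob}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[An asymptotic form of the minimal resolution conjecture]{An asymptotic form of the minimal resolution conjecture for general points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The minimal resolution conjecture predicts the graded Betti numbers of $s$ general points in $\PP^r$. It is false for certain $s$ slightly larger than $r$, and Hirschowitz and Simpson proved it when $s$ is extremely large compared to $r$. We show that in characteristic zero the conjecture is asymptotically correct as soon as $s/r$ is large: the number of points at which each Betti number appears or disappears is asymptotic to the predicted number. We also show that, for large $r$, the conjecture holds exactly for almost all $s$ beyond a polynomial in $r$. In place of degeneration arguments, we use a criterion for a sum of independent random subspaces to have the expected dimension.
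\end{abstract}

\maketitle

Let $\Gamma$ be a set of $s>r$ general points in the projective space $\PP^r$ over an algebraically closed field of characteristic zero. Let $S$ be the homogeneous coordinate ring of $\PP^r$ and $I\subset S$ the ideal of $\Gamma$. Write $N_k=\binom{r+k}{k}$ for the dimension of $S_k$, and let $d\geq 2$ be the integer with $N_{d-1}\leq s<N_d$. The minimal free resolution of $I$ has terms
$$F_p=S(-d-p)^{a_p}\oplus S(-d-p-1)^{b_p},\qquad 0\leq p\leq r-1.$$
The Hilbert function of $\Gamma$ determines $a_0$, $b_{r-1}$, and the differences
\begin{equation}\label{eq: difference}
a_p-b_{p-1}=\binom{r}{p}(\rho_p-s),\qquad\text{where}\quad \rho_p=\frac{d}{d+p}N_d.
\end{equation}
Lorenzini's {\em minimal resolution conjecture} \cite{Lor93} states that $a_pb_{p-1}=0$ for $1\leq p\leq r-1$. Equivalently, $a_p$ should vanish when $s\geq\rho_p$, and $b_{p-1}$ should vanish when $s\leq \rho_p$.

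The conjecture is classical for $r=2$. Ballico and Geramita proved it for $r=3$ \cite{BG86}, and Walter for $r=4$ \cite{Wal95}. Hirschowitz and Simpson proved it for each $r$ and all sufficiently large $s$ \cite{HS96}, with a bound on $s$ that is more than exponential in $r$. At the other end of the range, Green and Lazarsfeld showed that $b_{p-1}=0$ when $s\leq 2r+1-p$ \cite{GL88}. However, following computations of Schreyer, Eisenbud and Popescu showed that the conjecture is false for every $r\geq 6$ other than $9$ \cite{EP99}; see also their work with Schreyer and Walter \cite{EPSW02}. These counterexamples have $s=r+O(\sqrt r)$.

This leaves the problem of deciding how far from the truth the conjecture can be between the two extremes. The problem has recently come up in cryptography. Randriambololona's subexponential distinguisher for Goppa codes \cite{Ran25} rests on the heuristic that, for $d=2$ and random points over a finite field, the numbers $a_p$ vanish where the conjecture says they do. In his asymptotic analysis, the ratio $s/r$ tends slowly to infinity.

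We prove that the conjecture is asymptotically correct whenever $s/r$ tends to infinity, uniformly in $r$, $d$, and $p$.

\begin{theorem}\label{theorem: asymptotic}
For every $\varepsilon>0$ there is a constant $C$ such that the following hold whenever $s\geq Cr$ and $1\leq p\leq r-1$.
\begin{enumerate}
\item If $s\geq(1+\varepsilon)\rho_p$, then $a_p=0$.
\item If $s\leq(1-\varepsilon)\rho_p$, then $b_{p-1}=0$.
\end{enumerate}
\end{theorem}

For $d\geq 8$ our error term is smaller than the gaps between the numbers $\rho_p$, and we obtain the conjecture itself for most $s$.

\begin{theorem}\label{theorem: almost all}
The following hold for all sufficiently large $r$.
\begin{enumerate}
\item If $s\geq\binom{r+7}{7}$, then $a_pb_{p-1}\neq0$ for at most one $p$.
\item For every $B\geq\binom{r+8}{8}$, the minimal resolution conjecture fails for at most $7r^{-1/5}B$ of the integers $s\leq B$.
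\end{enumerate}
\end{theorem}

The closest earlier estimate we know of comes from work of Blomenhofer and Casarotti on secant varieties \cite{BC23}. Their argument, recalled in Proposition~\ref{proposition: stationarity}, shows that $a_pb_{p-1}=0$ when $|s-\rho_p|\geq\binom rp$. For $p$ near $r/2$ this gives information only when $s$ is exponential in $r$. We use it when $d>r$ and when $r$ is bounded.

As in \cite{HS96}, the question is whether the sum of $s$ subspaces, one for each point, has the expected dimension. The difficulty is that the ambient space can have dimension $D$ exponential in $r$. We choose the points independently at random and prove that it is enough for sets of somewhat more than $\log D$ of the subspaces to be nearly orthogonal. This in turn depends only on the inner products between the points.

Our results have three limitations. They do not decide the conjecture for $s$ very close to some $\rho_p$. They do not give sharp asymptotics when $s/r$ is bounded. Finally, the proof uses characteristic zero, so Randriambololona's heuristic over a fixed finite field remains open.

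\begin{example}
The smallest counterexample in \cite{EP99} is $11$ points in $\PP^6$. Here $d=2$ and $\rho_3=11.2$. The conjecture predicts $(a_3,b_2)=(4,0)$, and the true value is $(5,1)$.

Now let $s/r\to\infty$ and $s/r^2\to0$, so that $d=2$ and $\rho_p=(r+1)(r+2)/(p+2)$. By Theorem~\ref{theorem: asymptotic} and \eqref{eq: difference}, the last $p$ with $a_p\neq0$ and the first $p$ with $b_p\neq 0$ are both asymptotic to $r^2/s$. For instance, the resolution of $\lfloor r^{3/2}\rfloor$ general points is linear for $(1+o(1))\sqrt r$ steps, and its linear strand stops after $(1+o(1))\sqrt r$ steps.
\end{example}

\section{Comparing syzygies to sums of subspaces}

In this section we translate the conjecture into a statement about subspaces of an irreducible representation and record the properties of these subspaces that we need. The translation is standard; see \cite{HS96}. The Betti numbers of general points are determined by the generic ranks of matrices of polynomials with integer coefficients, so we may and do work over $\CC$.

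Fix $d\geq2$ and $1\leq p\leq r-1$, and write $\rho=\rho_p$. Note that $N_{d-1}\leq\rho\leq N_d$. Let $V=S_1$, let $\kappa$ be the Koszul differential on $\Lambda V\otimes S$, and set
$$W=\kappa(\Lambda^{p+1}V\otimes S_{d-1})=\ker\left(\kappa:\Lambda^pV\otimes S_d\rightarrow\Lambda^{p-1}V\otimes S_{d+1}\right).$$
Then $W=H^0(\PP^r,\Omega^p(p+d))$ is the irreducible representation of $GL(V)$ with highest weight $(d,1^p)$, and its dimension is
$$D=\binom{r+d}{p+d}\binom{p+d-1}{p}=\binom rp\rho.$$

Give $V$ a Hermitian inner product, linear in the first variable. It induces inner products on exterior and symmetric powers, which we normalize so that $\langle u^k,v^k\rangle=\langle u,v\rangle^k$. A unit vector $u\in V$ determines the point of $\PP^r$ at which the linear forms in $u^\perp$ vanish, and $f\mapsto\langle f,u^k\rangle$ is evaluation of $f\in S_k$ at this point. Let
$$\ev_u:W\rightarrow\Lambda^pV$$
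be the restriction to $W$ of the map $\alpha\otimes f\mapsto\langle f,u^d\rangle\alpha$. If $\iota_u$ denotes contraction with $\langle\,\cdot\,,u\rangle$, then
\begin{equation}\label{eq: evaluation}
\ev_u(\kappa(\phi\otimes g))=\langle g,u^{d-1}\rangle\,\iota_u\phi.
\end{equation}
Hence the image of $\ev_u$ is $\Lambda^p(u^\perp)$. Let $T_u\subset W$ be the orthogonal complement of $\ker \ev_u$, and let $Q_u$ be the orthogonal projection onto $T_u$. Thus $\dim T_u=\binom rp$.

\begin{proposition}\label{proposition: Betti numbers}
If $u_1,\ldots,u_s$ represent the points of $\Gamma$, then $a_p$ and $b_{p-1}$ are the dimensions of the kernel and cokernel of
\begin{equation}\label{eq: total evaluation}
(\ev_{u_1},\ldots,\ev_{u_s}):W\rightarrow\bigoplus_{j=1}^s\Lambda^p(u_j^\perp).
\end{equation}
\end{proposition}

\begin{proof}
We compute with the Koszul complex. Since $I_{d-1}=0$, the space $\Tor_p(I,\CC)_{p+d}$ is $W\cap(\Lambda^pV\otimes I_d)$, which is the kernel of \eqref{eq: total evaluation}. Let $R=S/I$. The space $\Tor_{p-1}(I,\CC)_{p+d}=\Tor_p(R,\CC)_{p+d}$ is the homology of
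$$\Lambda^{p+1}V\otimes R_{d-1}\rightarrow\Lambda^pV\otimes R_d\rightarrow\Lambda^{p-1}V\otimes R_{d+1}.$$
Evaluation identifies $R_d$ and $R_{d+1}$ with $\CC^s$. The second map becomes $\bigoplus_j\iota_{u_j}$, whose kernel is $\bigoplus_j\Lambda^p(u_j^\perp)$, and the first map has the same image as \eqref{eq: total evaluation}.
\end{proof}

This proves \eqref{eq: difference}. The rank of \eqref{eq: total evaluation} is lower semicontinuous on $(\PP^r)^s$. Therefore $a_p=0$ if $\sum_jT_{u_j}=W$ for a single choice of $u_1,\ldots,u_s$, and $b_{p-1}=0$ if this sum is direct for a single choice.

\begin{lemma}\label{lemma: design}
If $u$ is a uniformly distributed unit vector, then $\EE Q_u=\rho^{-1}\id_W$. Moreover, there is a set $Z$ of at most $N_d^2$ unit vectors such that, for every unitary operator $g$ on $V$, the same equation holds for some probability measure on $gZ$.
\end{lemma}

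\begin{proof}
In the uniform case, $\EE Q_u$ is a scalar by Schur's lemma, and its trace is $\binom rp=D/\rho$.

The stabilizer of $u$ in the unitary group acts irreducibly on $T_u\cong\Lambda^p(u^\perp)$. Hence $\ev_u^*\ev_u$ is a positive multiple of $Q_u$, and by homogeneity the multiple does not depend on $u$. Now $\ev_u^*\ev_u$ is the compression to $W$ of $\id\otimes P_u$, where $P_u$ is the orthogonal projection of $S_d$ onto $\CC u^d$. So $Q_u$ is a linear function of $P_u$. The operators $P_u$ form a compact subset of a real affine space of dimension $N_d^2-1$. By Carath\'eodory's theorem, their uniform average is a convex combination of at most $N_d^2$ of them. This gives $Z$ and a measure on it, and conjugating by $g$ gives the statement for $gZ$.
\end{proof}

We write $|\cdot|$ for the norm of a vector or the Hilbert--Schmidt norm of a matrix, and $|\cdot|_{\op}$ for the operator norm. We say subspaces $T_1,\ldots,T_m$ are {\em $\delta$-orthogonal} if
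$$(1-\delta)\sum_j|v_j|^2\leq\Big|\sum_jv_j\Big|^2\leq(1+\delta)\sum_j|v_j|^2\qquad\text{for all } v_j\in T_j.$$
This is the analogue for subspaces of the restricted isometry condition of Cand\`es and Tao \cite{CT05}. Given a matrix $X$ whose columns are unit vectors $u_1,\ldots,u_m$, let $E_k(X)$ be the $m\times m$ matrix with zero diagonal whose $(i,j)$-th entry for $i\neq j$ is $\langle u_j,u_i\rangle^k$.

\begin{lemma}\label{lemma: Gram matrix}
If $|E_{d-1}(X)|_{\op}\leq\delta$, then $T_{u_1},\ldots,T_{u_m}$ are $\delta$-orthogonal.
\end{lemma}

\begin{proof}
By Schur's lemma, the adjoint $\kappa^*:W\rightarrow\Lambda^{p+1}V\otimes S_{d-1}$ is a positive multiple of an isometry. By \eqref{eq: evaluation}, the map $\kappa$ sends $\Lambda^{p+1}V\otimes(u^{d-1})^\perp$ into $\ker\ev_u$. Thus for $v_j\in T_{u_j}$ we can write $\kappa^*v_j=\phi_j\otimes u_j^{d-1}$. The Gram matrix of the vectors $u_j^{d-1}$ is $\id+E_{d-1}(X)$, so the lines they span are $\delta$-orthogonal. Apply this to each coordinate of the $\phi_j$ in an orthonormal basis of $\Lambda^{p+1}V$, and add the inequalities.
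\end{proof}

The next statement is an instance of an argument of Blomenhofer and Casarotti \cite{BC23}, which has its roots in work of \AA dlandsvik \cite{Ad87}. We include the short proof because their applications are to secant varieties.

\begin{proposition}\label{proposition: stationarity}
If $|s-\rho|\geq\binom rp$, then $a_pb_{p-1}=0$.
\end{proposition}

\begin{proof}
Let $n=\binom rp$. For $x\in\PP^r$, let $L_x\subset W^*$ be the annihilator of the kernel of evaluation at $x$. For a list $\mathbf{y}$ of points, let $\Sigma(\mathbf y)$ be the sum of the corresponding spaces. Let $\Delta_i$ be the amount by which the $i$-th of a list of general points increases the dimension of this sum. Then $n=\Delta_1\geq\Delta_2\geq\cdots$.

We claim that $\Delta_{i+1}=\Delta_i<n$ forces $\Delta_i=0$. Under this hypothesis, for a general point $x$ and a list $\mathbf y$ of $i-1$ general points, the space $L_x\cap\Sigma(\mathbf y)$ is nonzero and does not change when a general point is added to $\mathbf y$. Adding one point and deleting another, $i-1$ times, we find that $L_x\cap\Sigma(\mathbf y)=L_x\cap\Sigma(\mathbf z)$ for a general list $\mathbf z$ of $i-1$ points. The vectors lying in $\Sigma(\mathbf z)$ for general $\mathbf z$ therefore form a nonzero subspace of $W^*$. This subspace is $GL(V)$-invariant, so it is $W^*$, and $\Delta_i=0$.

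Let $i_0$ be the last index with $\Delta_{i_0}=n$ and $i_1$ the last index with $\Delta_{i_1}>0$. The claim gives $i_0\leq\rho\leq i_1<i_0+n$. The map \eqref{eq: total evaluation} is surjective for $s\leq i_0$ and injective for $s\geq i_1$.
\end{proof}

\section{Sums of independent random subspaces}

This section contains the main step of the proof, which makes no reference to points or syzygies. We use the orthogonal decomposition of a function of independent random variables due to Hoeffding \cite{Hoe48} and to Efron and Stein \cite{ES81}. The dimension of the ambient space enters only through its logarithm, as it does in the estimates of Haagerup and Thorbj\o rnsen for random matrices with matrix coefficients \cite{HT99}.

\begin{theorem}\label{theorem: random subspaces}
Let $W$ be a Hermitian space of dimension $D$. Let $T_1,\ldots,T_s$ be independent random subspaces of $W$ whose orthogonal projections satisfy $\EE Q_j=\rho^{-1}\id_W$. Let $0<\delta\leq1/4$, and let $m$ be an integer with $1\leq m\leq\min(s,\delta\rho)$. Suppose that, for each set $A$ of $m$ indices, the family $(T_j)_{j\in A}$ is $\delta$-orthogonal with probability at least $1-\eta$. Suppose also that
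\begin{equation}\label{eq: hypotheses}
(1+\delta)^m>2sD\qquad\text{and}\qquad m^2\left(\frac{4es}{m}\right)^m\eta\leq\frac{1}{2sD}.
\end{equation}
\begin{enumerate}
\item If $s\geq(1+4\delta)\rho$, then $\sum_jT_j=W$ with positive probability.
\item If $s\leq(1-4\delta)\rho$, then the sum $\sum_jT_j$ is direct with positive probability.
\end{enumerate}
\end{theorem}

\begin{proof}
For a bounded matrix-valued function $F$ of $T_1,\ldots,T_s$, write $\|F\|^2=\EE|F|^2$. Let $\EE_j$ denote averaging over $T_j$ alone, and for $A\subseteq\{1,\ldots,s\}$ set
$$F_A=\prod_{i\in A}(1-\EE_i)\prod_{i\notin A}\EE_i\,F.$$
Then $F=\sum_AF_A$, components indexed by different sets are orthogonal, and $F_A$ depends only on $(T_i)_{i\in A}$. If $|F|\leq1$ everywhere, then $|F_A|\leq2^{\#A}$ everywhere. For $j\in A$, write $A-j$ for $A\setminus\{j\}$. We have
\begin{equation}\label{eq: two components}
F_A+F_{A-j}=\prod_{i\in A-j}(1-\EE_i)\prod_{i\notin A}\EE_i\,F,
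\end{equation}
and the operator on the right commutes with left multiplication by $Q_j$. Also,
\begin{equation}\label{eq: independent}
\|Q_jG\|^2=\rho^{-1}\|G\|^2\qquad\text{if $G$ does not depend on $T_j$.}
\end{equation}

Let $\gamma=m(4es/m)^m\eta$, so that $\binom s\ell m4^m\eta\leq\gamma$ for $\ell\leq m$. Assuming that the conclusion of (1) or (2) fails almost surely, we will construct numbers $y_0,\ldots,y_m$ with
\begin{equation}\label{eq: growth}
y_0\geq\frac1{sD},\qquad y_m\leq1,\qquad(1+\delta)y_{\ell-1}\leq y_\ell+\gamma\quad\text{for }1\leq \ell\leq m.
\end{equation}
This is impossible, since the last two conditions and \eqref{eq: hypotheses} give
$$y_0\leq(1+\delta)^{-m}+m\gamma<\frac1{sD}.$$

For (1), let $\Psi$ be the orthogonal projection onto the nonzero space $(\sum_jT_j)^\perp$, divided by its rank. Then $\tr\Psi=1$ and $|\Psi|\leq1$. Set
$$y_\ell=\sum_{\#A=\ell}\|\Psi_A\|^2.$$
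Then $y_m\leq\|\Psi\|^2\leq1$, and $y_0=|\EE\Psi|^2\geq1/D$ because $\EE\Psi$ has trace $1$.

Let $\#A=\ell$ with $1\leq\ell\leq m$. Since $Q_j\Psi=0$, equation \eqref{eq: two components} gives $Q_j\Psi_A=-Q_j\Psi_{A-j}$ for $j\in A$. When $(T_j)_{j\in A}$ is $\delta$-orthogonal, the summation map $\bigoplus_{j\in A}T_j\rightarrow W$ has norm at most $\sqrt{1+\delta}$. So does its adjoint, which means that $\sum_{j\in A}|Q_jw|^2\leq(1+\delta)|w|^2$ for all $w\in W$. We apply this to the columns of $\Psi_A$. On the remaining event, which has probability at most $\eta$, we use $|\Psi_A|\leq2^m$. Together with \eqref{eq: independent}, this gives
$$\rho^{-1}\sum_{j\in A}\|\Psi_{A-j}\|^2=\sum_{j\in A}\|Q_j\Psi_A\|^2\leq(1+\delta)\|\Psi_A\|^2+m4^m\eta.$$
Summing over $A$, we obtain
$$\frac{s-\ell+1}{\rho}\,y_{\ell-1}\leq(1+\delta)y_\ell+\gamma.$$
Since $s-m\geq(1+3\delta)\rho\geq(1+\delta)^2\rho$, this proves \eqref{eq: growth}.

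For (2), let $\Phi$ be the orthogonal projection of $W^s$ onto the nonzero space
$$\Big\{(v_1,\ldots,v_s)\ \Big|\ v_j\in T_j,\ \sum_jv_j=0\Big\},$$
divided by its rank. Let $\Phi^j\in\Hom(W^s,W)$ be its $j$-th block row. Then $Q_j\Phi^j=\Phi^j$, $\sum_j\Phi^j=0$, and $\sum_j|\Phi^j|^2\leq1$. This time set
$$y_\ell=\sum_{\#A=\ell}\ \sum_{j\notin A}\|\Phi^j_A\|^2.$$
As before, $y_m\leq1$ and $y_0=|\EE\Phi|^2\geq1/(sD)$.

Let $\#A=\ell$ with $1\leq\ell\leq m$, and for $j\in A$ let $G_j=\Phi^j_A+\Phi^j_{A-j}$. By \eqref{eq: two components}, we have $Q_jG_j=G_j$ and $|G_j|\leq2^m$. By orthogonality and \eqref{eq: independent},
$$\|\Phi^j_{A-j}\|^2=\EE\langle\Phi^j_{A-j},G_j\rangle=\EE\langle Q_j\Phi^j_{A-j},G_j\rangle\leq\rho^{-1/2}\|\Phi^j_{A-j}\|\,\|G_j\|,$$
so $\|G_j\|^2\geq\rho\|\Phi^j_{A-j}\|^2$. The columns of $G_j$ lie in $T_j$. Using $\delta$-orthogonality where it holds, we get
\begin{equation}\label{eq: lower bound}
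\Big\|\sum_{j\in A}G_j\Big\|^2\geq(1-\delta)\rho\sum_{j\in A}\|\Phi^j_{A-j}\|^2-m4^m\eta.
\end{equation}
On the other hand, $\sum_{j=1}^s\Phi^j_A=0$, so
$$\sum_{j\in A}G_j=-\sum_{j\notin A}\Phi^j_A+\sum_{j\in A}\Phi^j_{A-j}.$$
Orthogonality and the Cauchy--Schwarz inequality now give
\begin{equation}\label{eq: upper bound}
\Big\|\sum_{j\in A}G_j\Big\|^2\leq s\sum_{j\notin A}\|\Phi^j_A\|^2+\sum_{j\in A}\|\Phi^j_{A-j}\|^2.
\end{equation}
Comparing \eqref{eq: lower bound} with \eqref{eq: upper bound} and summing over $A$, we obtain
$$\big((1-\delta)\rho-1\big)\,y_{\ell-1}\leq s\,y_\ell+\gamma.$$
Since $\delta\rho\geq1$, the coefficient on the left is at least $(1-2\delta)\rho\geq(1+\delta)s$. This proves \eqref{eq: growth}.
\end{proof}

\section{Nearly orthogonal configurations of points}

To apply Theorem~\ref{theorem: random subspaces}, we need to bound $|E_{d-1}(X)|_{\op}$ with very small probability of failure. For $d=2$, uniformly distributed points are good enough. For $d\geq3$, we draw each point from its own copy of the finite set $Z$ and arrange for the probability of failure to be zero.

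Throughout this section, a {\em uniform matrix} is an $(r+1)\times m$ matrix whose columns are independent, uniformly distributed unit vectors. We use concentration of measure on products of spheres, due to Gromov and Milman \cite{GM83} (see also \cite[Chapter 2]{Led01}).

\begin{theorem}\label{theorem: concentration}
There is an absolute constant $c>0$ with the following property. Let $f$ be a real function of a matrix with unit columns such that $|f(X)-f(X')|\leq L|X-X'|$. If $X$ is a uniform matrix and $M$ is a median of $f(X)$, then for all $t>0$
$$\Prob\big(|f(X)-M|>t\big)\leq2\exp(-crt^2/L^2).$$
\end{theorem}

The following consequence is standard.

\begin{lemma}\label{lemma: linear case}
There are absolute constants $c_0,C_0>0$ such that a uniform matrix $X$ satisfies, for all $t>0$,
$$\Prob\big(|E_1(X)|_{\op}>4t+2t^2\big)\leq C_0\,81^m\exp(-c_0rt^2).$$
\end{lemma}

\begin{proof}
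For a unit vector $a\in\CC^m$, the function $f(X)=|Xa|$ satisfies Theorem~\ref{theorem: concentration} with $L=1$, and $\EE f^2=1$. Hence $|M-1|\leq(\EE(f-M)^2)^{1/2}=O(r^{-1/2})$. It follows that $|f-1|\leq t$ outside an event of probability at most $C_0\exp(-c_0rt^2)$. The unit sphere of $\CC^m$ has a $\frac14$-net with at most $81^m$ elements, and the norm of the Hermitian matrix $E_1(X)=X^*X-\id$ is at most twice the maximum of $\big||Xa|^2-1\big|$ over this net.
\end{proof}

Now let $Z$ be as in Lemma~\ref{lemma: design}. Given unitary operators $g_1,\ldots,g_s$ on $V$, a {\em transversal} is a matrix with columns $g_{j_1}z_1,\ldots,g_{j_m}z_m$, where $j_1<\cdots<j_m$ and $z_1,\ldots,z_m\in Z$.

\begin{proposition}\label{proposition: transversals}
Let $r$ be larger than a suitable absolute constant, let $3\leq d\leq r$, and let $N_{d-1}\leq s<N_d$. Suppose that either
\begin{enumerate}
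\item $m=\lceil r^{6/5}\rceil$ and $\delta=r^{-1/11}$, or
\item $d\geq8$, $m=\lceil80r^{11/5}\rceil$, and $\delta=r^{-6/5}/8$.
\end{enumerate}
Then there are $g_1,\ldots,g_s$ such that $|E_{d-1}(X)|_{\op}\leq\delta$ for every transversal $X$.
\end{proposition}

\begin{proof}
Choose the $g_j$ independently according to Haar measure. There are at most $(sN_d^2)^m\leq N_d^{3m}$ transversals, and each is a uniform matrix.

Two independent uniform unit vectors satisfy $\Prob(|\langle u,v\rangle|^2>t)=(1-t)^r$ for $0\leq t\leq 1$. Define $\mu>0$ by $\mu^2=1-N_d^{-7/r}$. With probability at least $1-1/N_d$,
\begin{equation}\label{eq: coherence}
|\langle g_iz,g_jz'\rangle|\leq\mu\qquad\text{for all $i\neq j$ and $z,z'\in Z$.}
\end{equation}
Since $N_d\leq(r+1)^d$ and $N_d\leq4^r$, we have
\begin{equation}\label{eq: mu}
\mu^2\leq\frac{7d\log(r+1)}{r}\qquad\text{and}\qquad\mu^2\leq1-4^{-7}.
\end{equation}

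First suppose $d\geq4$. We claim that $\mu^{d-1}\leq r^{-1.45}$, and that $\mu^{d-1}\leq r^{-3.45}$ if $d\geq8$. For $d\leq20$, this follows from the first bound in \eqref{eq: mu}. For $20<d\leq\sqrt r$, the same bound gives $\mu^2\leq r^{-2/5}$ and hence $\mu^{d-1}\leq r^{-4}$. For $d>\sqrt r$, the second bound gives $\mu^{d-1}\leq r^{-4}$. When \eqref{eq: coherence} holds, every transversal therefore satisfies $|E_{d-1}(X)|_{\op}\leq m\mu^{d-1}\leq\delta$, in both cases (1) and (2).

Now suppose $d=3$, so we are in case (1). Let $\mathcal U$ be the set of matrices $X$ with $m$ unit columns such that $|X|_{\op}\leq2r^{1/8}$ and distinct columns have inner product at most $\mu$ in absolute value. By Lemma~\ref{lemma: linear case} with $t=r^{1/8}$, a uniform matrix violates the first condition with probability at most $C_081^m\exp(-c_0r^{5/4})$. The logarithm of the number of transversals is $O(r^{6/5}\log r)$. Together with \eqref{eq: coherence}, this shows that all transversals lie in $\mathcal U$ with probability $1-o(1)$.

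For $X,X'\in\mathcal U$, we have
$$|E_2(X)-E_2(X')|\leq2\mu\,|X^*X-X'^*X'|\leq8\mu r^{1/8}|X-X'|\leq r^{-1/3}|X-X'|.$$
Hence $|E_2(X)|_{\op}$ agrees on $\mathcal U$ with a function $f$ that satisfies Theorem~\ref{theorem: concentration} with $L=r^{-1/3}$, namely
$$f(X)=\min_{X'\in\mathcal U}\big(|E_2(X')|_{\op}+L|X-X'|\big).$$

We bound the median of $f$ using a fourth moment. For a uniform unit vector $u$, the projection of $S_k$ onto $\CC u^k$ has average $N_k^{-1}\id$. Expand the trace of $E_2(X)^4$ as a sum over closed walks, and group the walks according to whether they visit four, three, or two indices. For a uniform matrix this gives
$$\EE\tr E_2(X)^4\leq\frac{m^4}{N_2^3}+\frac{2m^3}{N_2^2}+\frac{m^2}{N_4}=O(r^{-2/5})=o(\delta^4).$$
By Markov's inequality, $|E_2(X)|_{\op}\leq\delta/2$ with probability $1-o(1)$. Since also $X\in\mathcal U$ with probability $1-o(1)$, the median of $f$ is at most $\delta/2$. Theorem~\ref{theorem: concentration} gives
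$$\Prob(f(X)>\delta)\leq2\exp(-cr^{5/3}\delta^2/4)\leq2\exp(-cr^{5/4}).$$
Thus with probability $1-o(1)$, every transversal lies in $\mathcal U$ and satisfies $f(X)\leq\delta$.
\end{proof}

\section{Maximal rank and the main theorems}

We first combine the previous sections into explicit estimates and then deduce Theorems~\ref{theorem: asymptotic} and~\ref{theorem: almost all}.

\begin{proposition}\label{proposition: estimates}
There are absolute constants $\theta_0>0$ and $r_0$ such that $a_pb_{p-1}=0$ in each of the following cases.
\begin{enumerate}
\item $d=2$, $p\leq\theta_0r$, and $|s-\rho_p|\geq4(p/r)^{1/4}\rho_p$.
\item $3\leq d\leq r$, $r\geq r_0$, and $|s-\rho_p|\geq4r^{-1/11}\rho_p$.
\item $8\leq d\leq r$, $r\geq r_0$, and $|s-\rho_p|\geq\frac12r^{-6/5}\rho_p$.
\end{enumerate}
\end{proposition}

\begin{proof}
In each case we choose independent random unit vectors $u_1,\ldots,u_s$ and verify the hypotheses of Theorem~\ref{theorem: random subspaces} for $T_j=T_{u_j}$. Proposition~\ref{proposition: Betti numbers} and semicontinuity then give the result.

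For (1), let the $u_j$ be uniform, so that Lemma~\ref{lemma: design} applies. Set
$$\theta=p/r,\qquad\delta=\theta^{1/4},\qquad m=\lceil\theta^{2/3}r\rceil\leq2\theta^{2/3}r.$$
If $s>3\rho$, it suffices to show that $\lfloor3\rho\rfloor$ of the subspaces span $W$, so we may assume $s\leq3\rho$. Both $s$ and $\rho$ are larger than $r$, so for small $\theta$ we have $\delta\leq 1/4$ and $m\leq\min(s,\delta\rho)$. By Lemma~\ref{lemma: Gram matrix} and Lemma~\ref{lemma: linear case} with $t=\delta/6$, we can take
$$\eta=C_0\,81^m\exp(-c_0\theta^{1/2}r/36).$$
We have $\rho=(r+1)(r+2)/(p+2)\leq6r/\theta=6p/\theta^2$ and $\binom rp\leq(e/\theta)^p$. Hence
$$\log(2sD)=O\big(\theta r\log(1/\theta)\big)\qquad\text{and}\qquad s/m\leq18\theta^{-5/3}.$$
Since $m\log(1+\delta)\geq\theta^{11/12}r/2$, the first condition in \eqref{eq: hypotheses} holds for small $\theta$. So does the second, because
$$\log\left(2sD\,m^2(4es/m)^m\eta\right)\leq O\big(\theta^{2/3}r\log(1/\theta)\big)-c_0\theta^{1/2}r/36.$$

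For (2) and (3), take $m$, $\delta$, and $g_1,\ldots,g_s$ from cases (1) and (2) of Proposition~\ref{proposition: transversals}, respectively. Draw $u_j$ from the measure on $g_jZ$ given by Lemma~\ref{lemma: design}. By Lemma~\ref{lemma: Gram matrix}, we can take $\eta=0$. For large $r$, we have $m\leq\delta N_{d-1}\leq\min(s,\delta\rho)$ and $m\delta\geq10r$. Finally, $s\leq4^r$ and $D\leq8^r$, so
$$(1+\delta)^m\geq e^{5r}>2sD.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: asymptotic}]
We may assume $\varepsilon\leq1$. By \eqref{eq: difference}, it suffices to prove $a_pb_{p-1}=0$ when $|s-\rho_p|\geq\varepsilon\rho_p$. Choose $0<\theta\leq\theta_0$ with $4\theta^{1/4}\leq\varepsilon$. Choose $r_1\geq\max(r_0,1/\theta)$ so that $4r^{-1/11}\leq\varepsilon$ and $2^r\leq\varepsilon\binom{2r}{r}$ for all $r\geq r_1$. Let
$$C=\max\left(12/\theta,\ 2^{r_1+1}/\varepsilon\right).$$

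If $r<r_1$, then $\rho_p\geq N_{d-1}\geq s/(r+1)\geq C/2$. If $r\geq r_1$ and $d>r$, then $\rho_p\geq\binom{2r}r$. In both cases $\varepsilon\rho_p\geq2^r$, and Proposition~\ref{proposition: stationarity} applies. If $r\geq r_1$ and either $3\leq d\leq r$, or $d=2$ and $p\leq\theta r$, then Proposition~\ref{proposition: estimates} applies.

It remains to treat $r\geq r_1$, $d=2$, and $p>\theta r$. Let $q=\lfloor\theta r\rfloor\geq1$. Then $\rho_q\leq6r/\theta\leq s/2$, so $a_q=0$ by Proposition~\ref{proposition: estimates}(1). Thus $F_q$ is generated in degree $d+q+1$. Since the resolution is minimal, $F_p$ is generated in degree at least $d+p+1$, so $a_p=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: almost all}]
Let $\beta=r^{-1/5}$, and suppose $s\geq N_7$, so that $d\geq8$. We claim that $a_pb_{p-1}\neq0$ implies
\begin{equation}\label{eq: window}
|s-\rho_p|<\frac{\beta\rho_p}{r+d}.
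\end{equation}
For $d\leq r$, this follows from Proposition~\ref{proposition: estimates}(3). For $d>r$, note that $N_{d-1}/(r+d)$ is nondecreasing in $d$. The right side of \eqref{eq: window} is therefore at least $\beta\binom{2r}{r}/(2r+1)$, which exceeds $2^r$ for large $r$, and the claim follows from Proposition~\ref{proposition: stationarity}.

We have $N_d=\rho_0>\rho_1>\cdots>\rho_r=N_{d-1}$. The two gaps adjacent to $\rho_p$ are
$$\rho_{p-1}-\rho_p=\frac{\rho_p}{d+p-1}\qquad\text{and}\qquad\rho_p-\rho_{p+1}=\frac{\rho_p}{d+p+1},$$
and both are at least $\rho_p/(r+d)$. Since $\beta<1/2$, the intervals \eqref{eq: window} for different $p$ are disjoint. This proves (1).

For large $r$, we have $\beta\rho_p/(r+d)\geq\beta N_7/(r+8)\geq1$. Hence the interval \eqref{eq: window} contains at most $3\beta(\rho_p-\rho_{p+1})$ integers. If it contains some $s\leq B$, then $\rho_p\leq2B$. The intervals $(\rho_{p+1},\rho_p)$ are disjoint as both $p$ and $d$ vary, so the conjecture fails for at most $6\beta B$ integers $s$ with $N_7\leq s\leq B$. Finally, $N_7=8N_8/(r+8)\leq\beta B$. This proves (2).
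\end{proof}

\begin{remark}
Our results pass to general forms by taking a linear section. The ring $S/I$ is Cohen--Macaulay of dimension one, so a general linear form $\lambda$ is a nonzerodivisor on it. The image of $I$ in the polynomial ring $\overline S=S/\langle\lambda\rangle$ therefore has the same Betti numbers as $I$, and its part of degree $d$ has dimension $N_d-s$.

Let $U\subseteq\overline S_d$ be a general subspace of this dimension. The linear $p$-th syzygies of the ideal generated by $U$ form the kernel of the Koszul differential on $\Lambda^p\overline S_1\otimes U$. By semicontinuity, this kernel has dimension at most $a_p$. On $\Lambda^p\overline S_1\otimes\overline S_d$, the kernel has dimension $\binom rp(\rho_p-N_{d-1})$, and $U$ has codimension $s-N_{d-1}$ in $\overline S_d$. So the kernel for $U$ has dimension at least $\binom rp(\rho_p-s)$.

Consequently, whenever our theorems give $a_pb_{p-1}=0$, an ideal generated by $N_d-s$ general forms of degree $d$ in $r$ variables has exactly $\binom rp\max(\rho_p-s,0)$ linear $p$-th syzygies. For $p=1$, Hochster and Laksov proved this for every number of forms \cite{HL87}.
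\end{remark}

\end{document}
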